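\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Core}{Core}
\newcommand{\T}{\mathcal T}
\newcommand{\MCG}{\mathit{MCG}}
\newcommand{\hyp}{\mathbf H}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Weil--Petersson convex cores for subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Farb and Mosher defined convex cocompact subgroups of the mapping class group by a coarse condition, and left open whether such a group acts cocompactly on any convex subset of Teichm\"uller space. We prove that it does when convexity is taken in the Weil--Petersson metric, and that this property characterizes convex cocompactness. The proof is by way of a convex hull theorem: the Weil--Petersson convex hull of a cobounded quasiconvex set lies at bounded Teichm\"uller distance from that set. Every infinite convex cocompact subgroup therefore has a canonical convex core, on which the curvature is pinched and negative.
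\end{abstract}

\maketitle

\section{Introduction}

\subsection{Convex cocompactness and convexity}

A Kleinian group is convex cocompact when it acts cocompactly on a nonempty convex subset of $\hyp^n$. This happens exactly when its orbits are quasiconvex. The passage from the coarse condition to the exact one produces the convex core of the quotient manifold.

Let $S$ be a closed, oriented surface of genus at least $2$, with Teichm\"uller space $\T$ and extended mapping class group $\MCG$. Farb and Mosher \cite{FM} call a finitely generated subgroup $G<\MCG$ \emph{convex cocompact} if its orbits are quasiconvex in the Teichm\"uller metric. Several equivalent conditions are now known:
\begin{itemize}
\item the associated extension of $\pi_1(S)$ is word hyperbolic \cite{FM,Ham,MS};
\item $G$ embeds quasi-isometrically in the curve complex \cite{Ham,KL};
\item $G$ is stable in $\MCG$ \cite{DT};
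\item $G$ is undistorted and purely pseudo-Anosov \cite{BBKL}.
\end{itemize}
None of these provides a convex set. Farb and Mosher drew attention to the gap in \cite[\S1.1]{FM}. One can join orbit points by geodesics, join the new points by geodesics, and so on, but nothing was known to keep this process from running off to infinity modulo $G$.

We close the gap for the Weil--Petersson metric. From now on \emph{convex} refers to Weil--Petersson geodesics, and $\Hull(A)$ is the smallest closed convex subset of $\T$ containing $A$.

\begin{theorem}[Convex cocompact groups have convex cores]\label{Main}
For any subgroup $G<\MCG$ the following are equivalent.
\begin{enumerate}
\item $G$ is convex cocompact.
\item $G$ acts cocompactly on some nonempty closed convex subset of $\T$.
\item $G$ acts cocompactly on $\Hull(G\cdot K)$ for every nonempty compact $K\subset\T$.
\item There is a continuous, convex, $G$--invariant function $\T\to[0,\infty)$ which is proper on $\T/G$.
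\end{enumerate}
\end{theorem}

The convex sets lie in $\T$ itself, away from the strata of its completion. For finite $G$, statement (4) is Wolpert's convex exhaustion of $\T$ \cite{Wolpert87}. For infinite cyclic $G$, statement (2) is the existence of a Weil--Petersson axis \cite{DW}. We know of no earlier proof of (2) for nonelementary groups, even for Schottky groups.

\medskip\noindent\textbf{Warning.}
The question in \cite{FM} was asked for Teichm\"uller geodesics, and we do not answer it in that form. Teichm\"uller convexity is badly behaved even for metric balls \cite{FBR}. Nor do we construct new convex cocompact subgroups or address the other questions of \cite[\S1.4]{FM}.

\subsection{Convex hulls in the thick part}

The main step involves no group. A subset of $\T$ is \emph{$\mathcal B$--cobounded} if it projects into the bounded subset $\mathcal B$ of moduli space. It is \emph{$D$--quasiconvex} if every Teichm\"uller segment between two of its points stays within Teichm\"uller distance $D$ of it.

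\begin{theorem}[Convex hull theorem]\label{HullThm}
For each bounded subset $\mathcal B$ of moduli space and each $D\ge0$ there is an $R$ with the following property. If $A\subset\T$ is $\mathcal B$--cobounded and $D$--quasiconvex, then every point of $\Hull(A)$ is within Teichm\"uller distance $R$ of $A$.
\end{theorem}

Brock, Masur and Minsky \cite{BMM} proved that cobounded Teichm\"uller geodesics are fellow travelled by Weil--Petersson geodesics. That controls any fixed number of rounds of the joining process. Theorem~\ref{HullThm} controls all rounds at once.

For complete manifolds of pinched negative curvature the corresponding theorem is due to Anderson \cite{Anderson} and Bowditch \cite{Bowditch}. It is not a formal consequence of hyperbolicity: without a lower curvature bound, convex hulls can be enormous \cite{Ancona,Borbely}. The Weil--Petersson metric is incomplete, and its curvature is bounded neither from below nor away from zero. So those arguments do not apply to it.

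\subsection{An application}

\begin{corollary}[The convex core]\label{CoreCor}
Let $G<\MCG$ be infinite and convex cocompact. Among the nonempty closed convex $G$--invariant subsets of $\T$ there is a smallest one, $\Core(G)$. It is the hull of the axes of the pseudo-Anosov elements of $G$. The action of $G$ on it is cocompact, and after rescaling it is a $\mathrm{CAT}(-1)$ space.
\end{corollary}

Combining Theorem~\ref{Main} with \cite[Theorem 1.2]{FM} and its converse \cite{Ham,MS} gives a Riemannian criterion for hyperbolicity. Consider an extension $1\to\pi_1(S)\to\Gamma\to G\to1$. Then $\Gamma$ is word hyperbolic if and only if the monodromy action of $G$ on some nonempty closed convex subset of $\T$ is proper and cocompact.

\subsection{Some questions}

Our proof of Theorem~\ref{HullThm} argues by contradiction and gives no value for $R$.

\begin{question}
How does $R$ depend on $\mathcal B$, $D$ and the genus?
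\end{question}

\begin{question}
Is the hull of an orbit of a finitely generated Veech group cocompact away from the cusps? Does some condition of this kind give a good definition of geometric finiteness in $\MCG$?
\end{question}

\subsection{Sketches of proofs}

Length functions are convex, so on the hull of a finite set they are largest at points of that set. This alone says little, because every length function is unbounded on an infinite convex cocompact orbit. We borrow from Anderson \cite{Anderson} the idea of perturbing a convex function so as to cut a cap off a convex set. Here the room to perturb comes from Wolf's formula for the Hessian of length \cite{Wolf}. It shows that the convexity of $\ell_\beta$ is distributed over the surface in the same way as the geodesic $\beta$.

Section~\ref{SecPush} uses this to prove a uniform lengthening principle. Start at a point of a hull. Then, unless one runs into the generating set, one can lengthen $\beta$ by a definite factor without leaving the hull, while some curve crossing $\beta$ stays short.

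In Section~\ref{SecHull} we take a point of the hull which is nearly farthest from $A$. If the theorem fails, these points converge to a measured lamination. Repeated lengthening should then give points that are farther still. The danger is that length is gained by sliding parallel to $A$, passing from one subsurface to a disjoint one. We prevent this by choosing $\beta$ to see only one minimal component of the limit. One case escapes this argument, that of a closed component which is very short. A second maximum principle removes it.

\section{Background}

A \emph{curve} is an isotopy class of essential simple closed curves, while a \emph{closed curve} need not be simple. Both are identified with their geodesic representatives. We write $\ell_\alpha(y)$ for hyperbolic length at $y\in\T$, $d_\T$ for Teichm\"uller distance and $d$ for Weil--Petersson distance. Constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on the genus and on parameters fixed in the statement at hand. Fix a Bers constant $L$, so that every $y$ has a pants decomposition by curves of length at most $L$.

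\subsection{Currents and laminations}\label{SecCurrents}

We use the following facts from \cite{Bonahon}. The intersection number $i$ is a continuous symmetric bilinear form on geodesic currents. Each $x\in\T$ has a Liouville current $L_x$, with $i(L_x,\alpha)=\ell_\alpha(x)$.

Given a base point $x_0$, put $\norm{a}=i(L_{x_0},a)$ for a current $a$, and $\norm{y}=\norm{L_y}$ for $y\in\T$. The currents of norm $1$ form a compact set. Hence $\ell_\beta(y)\le C_\beta\norm y$ for each curve $\beta$. The function $\norm y$ is proper and has a positive lower bound. If $\norm{y_n}\to\infty$, the accumulation points of $L_{y_n}/\norm{y_n}$ are measured laminations, and this recovers Thurston's compactification. Wolpert's inequality gives
\begin{equation}\label{eqWolpert}
i(L_x,a)\le e^{2d_\T(x,x')}\,i(L_{x'},a).
\end{equation}

We also need Masur's results on a cobounded Teichm\"uller ray \cite{Masur1,Masur2}, in the form recalled in \cite[\S\S2.2, 3.2, 3.3]{FM}. The direction $\xi$ of such a ray is filling and uniquely ergodic, so a measured lamination $\nu$ with $i(\nu,\xi)=0$ is a multiple of $\xi$. If segments $[x_0,y_n]$ converge to the ray, then $y_n\to\xi$ in Thurston's compactification. Along the ray the extremal length of $\xi$ tends to $0$, and therefore so does its hyperbolic length.

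\subsection{The Weil--Petersson metric}

The metric is $\MCG$--invariant and negatively curved, any two points are joined by a unique geodesic, and each $\ell_\alpha$ is strictly convex \cite{Wolpert87,WolpertBook}. In particular $\T$ is a $\mathrm{CAT}(0)$ space, so $d(x,\cdot)^2$ has second derivative at least $2$ along unit speed geodesics. The hull of a finite set is compact, since it lies in a sublevel set of the length of a filling system of curves.

\begin{lemma}[Hessian of length]\label{Hessian}
To each unit tangent vector at $y\in\T$ one can assign a positive function $V$ on the hyperbolic surface $y$, with the following properties. Primes denote derivatives along the geodesic tangent to the vector.
\begin{enumerate}
\item $V(p)\asymp V(q)$ whenever $p$ and $q$ are within distance $1$.
\item For every closed curve $\alpha$, we have $\ell_\alpha''\asymp\int_\alpha V\,ds$ and $|\ell'_\alpha|\lesssim\int_\alpha\sqrt V\,ds$.
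\item $\int V\,dA\asymp1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be the harmonic Beltrami differential representing the vector, and let $V$ solve $(\Delta-2)V=-2|\mu|^2$. Integrating this equation gives (3).

Since $\Delta\log|\mu|^2=-4$ away from the zeros of $\mu$, we have $\Delta|\mu|^2\ge-4|\mu|^2$. Thus $(\Delta-2)(V-|\mu|^2/3)\le0$, and the minimum principle gives Wolf's inequality $|\mu|^2\le3V$. It follows that $|\Delta V|\le4V$. Now (1) is Harnack's inequality on $\hyp^2$.

The first variation formula gives $|\ell_\alpha'|\lesssim\int_\alpha|\mu|\,ds$. Wolf's formula \cite[Theorem 1.1]{Wolf}, valid for all closed geodesics, reads
$$\ell_\alpha''=\kappa_1\int_\alpha V\,ds+\kappa_2\int_\alpha(U_s^2+U^2)\,ds .$$
Here $\kappa_1,\kappa_2>0$ depend only on normalizations, $U$ is the periodic solution of $U_{ss}-U=-h$, and $h$ is the imaginary part of $\mu$ in the frame tangent to $\alpha$. The last integral equals $\int hU$, so by the Cauchy--Schwarz inequality it is at most $\int h^2\le3\int V$. This proves (2).
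\end{proof}

\begin{lemma}\label{LogDist}
For fixed $x_0$ we have $d(x_0,y)\lesssim\log(2+\norm y)$.
\end{lemma}

\begin{proof}
Let $P$ be a Bers pants decomposition of $y$. The collars of its curves have definite width, so $\ell_P(x_0)=i(L_{x_0},P)\lesssim\norm y$. Along the Teichm\"uller ray from $x_0$ in the direction $P$, the extremal length of $P$ decays exponentially. So after time $O(\log(2+\norm y))$ the ray reaches a point where $\ell_P$ is bounded. Finally, $d\lesssim d_\T$ by \cite{Linch}, and a sublevel set of $\ell_P$ has Weil--Petersson diameter bounded independently of $P$ \cite[\S2]{Brock}.
\end{proof}

\subsection{Collars and twisting}

The \emph{collar} of a curve $\gamma$ is its open $w$--neighborhood, where $\sinh w\,\sinh(\ell_\gamma/2)=1$. It is embedded, and disjoint curves have disjoint collars \cite{Buser}. If $\beta\ne\gamma$ is a curve, each component of its intersection with the collar crosses $\gamma$ once. A geodesic at distance $w$ from a lift $\tilde\gamma\subset\hyp^2$ projects orthogonally onto an interval of length $\ell_\gamma$. Hence:
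\begin{equation}\label{eqProj}
\parbox{0.8\textwidth}{a convex subset of $\hyp^2$ missing the collar of $\tilde\gamma$ projects to an interval in $\tilde\gamma$ of length at most $\ell_\gamma$.}
\end{equation}

When $\ell_\gamma$ is confined to a compact subset of $(0,\infty)$, the collar has bounded diameter and area bounded below. So if $\varphi$ is a fixed smooth function, Lemma~\ref{Hessian} gives, in that range,
\begin{equation}\label{eqCutoff}
|(\varphi\circ\ell_\gamma)''|\lesssim V(p)\lesssim1\qquad\text{for every $p$ in the collar of $\gamma$.}
\end{equation}

Let $\alpha$ be a curve crossing $\gamma$, and choose lifts that cross. The \emph{twisting} $\tw_y(\alpha)$ is the signed length of the projection of $\tilde\alpha$ to $\tilde\gamma$, divided by $\ell_\gamma(y)$. Other choices of lifts change it by a bounded amount. Set
$$m_\alpha(y)=2\log^+\frac1{\ell_\gamma(y)}+|\tw_y(\alpha)|\,\ell_\gamma(y).$$
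A curve $b$ is \emph{dual} to $\gamma$ in a pants decomposition $Q\ni\gamma$ if it misses the other curves of $Q$ and crosses $\gamma$ the least possible positive number of times, which is once or twice.

\begin{lemma}[Twisting]\label{Twist}
Let $\alpha,\alpha'$ be curves crossing $\gamma$.
\begin{enumerate}
\item Up to a bounded error, $\tw_y(\alpha)-\tw_y(\alpha')$ is independent of $y$. Up to a bounded error, the $k$th power of the Dehn twist about $\gamma$ changes $\tw_y(\alpha)$ by $k$.
\item $\ell_\alpha(y)\ge\bigl(\tfrac12|\tw_y(\alpha)|-1\bigr)\ell_\gamma(y)$.
\item If $b$ is dual to $\gamma$ in $Q$, then $\ell_b\le2m_b+O(1+\ell_Q)$. On a set where $\ell_Q$ is bounded, $\ell_b/i(b,\gamma)=m_b+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is due to Minsky \cite[\S3]{Minsky}.

For (2), note that $\tilde\alpha$ crosses two further lifts of $\gamma$, at distance $\ell_\alpha$ on either side of $\tilde\alpha\cap\tilde\gamma$. Apply \eqref{eqProj} to the half-planes behind them. This shows that the projection of $\tilde\alpha$ has length at most $2\ell_\alpha+2\ell_\gamma$.

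For (3), homotope $b$ to a path that alternates between segments of $\gamma$ and simple arcs orthogonal to $\gamma$ in the adjacent pairs of pants. By \eqref{eqProj} the segments have length $|\tw_y(b)|\ell_\gamma+O(\ell_\gamma)$. By the formulas for right-angled hexagons, the arcs have length at most $2\log^+(1/\ell_\gamma)+O(1+\ell_Q)$. This gives the upper bound. The two-sided estimate is the length formula of Choi, Rafi and Series \cite[\S3]{CRS}.
\end{proof}

\section{Moving about in a convex hull}\label{SecPush}

In this section $E\subset\T$ is a finite set and $C=\Hull(E)$. No constant depends on $E$.

\subsection{Cutting off a cap}

\begin{lemma}[Maximum principle]\label{Cap}
Let $U\subset\T$ be closed, convex and disjoint from $E$, and let $\psi\colon U\to\mathbf R$ be continuous and convex. For each $x\in C\cap U$ there is $y\in C\cap\partial U$ with $\psi(y)\ge\psi(x)$.
\end{lemma}

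\begin{proof}
If not, there is $s<\psi(x)$ such that $\psi<s$ on the compact set $C\cap\partial U$. The cap $O=\{y\in C\cap U:\psi(y)>s\}$ is open in $C$, contains $x$ and misses $E$.

Consider a segment with endpoints in $C-O$. It meets $U$ in a subsegment, possibly empty. Each end of this subsegment either lies on $\partial U$ or is an end of the whole segment. So $\psi\le s$ at both ends, and hence on the whole subsegment. Thus $C-O$ is a closed convex set containing $E$, contrary to the minimality of $C$.
\end{proof}

\subsection{Lengthening a curve}

For curves $\beta,\gamma$ that cross, let $c(y)$ be the length of the part of $\beta$ in the collar of $\gamma$. The next lemma approximates $c$ by a difference of length functions.

\begin{lemma}[Deleting a collar]\label{Flat}
Fix $B>0$, and let $n=i(\beta,\gamma)>0$. There is a positive combination $\beta^\flat$ of closed curves such that, on the set $\{\ell_\gamma\le B\}$,
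$$\ell_\beta-\ell_{\beta^\flat}=c+O(n)\qquad\text{and}\qquad \ell_{\beta^\flat}''\lesssim\int_\beta V\,ds .$$
The constants depend on $B$, but not on $\beta$ or $\gamma$.
\end{lemma}

\begin{proof}
Cut $\beta$ along $\gamma$ into arcs $\beta_1,\ldots,\beta_n$. A lift of $\beta_k$ joins two lifts $\tilde\gamma,\tilde\gamma'$ of $\gamma$, at distance $p\ge2w$ say. Let $z,z'$ be the points where their common perpendicular meets the boundaries of their collars.

Let $q$ be the point where $\tilde\beta$ leaves the collar of $\tilde\gamma$. The ray of $\tilde\beta$ beyond $q$ meets the half-plane behind $\tilde\gamma'$. Applying \eqref{eqProj} to these two convex sets shows that $q$ and $z$ project to points of $\tilde\gamma$ at most $2\ell_\gamma$ apart. So their distance is at most $2\ell_\gamma\cosh w=O(1)$. The same holds at the other end. Thus the part of $\beta_k$ outside the collar fellow travels $[z,z']$, and has length $p-2w+O(1)$.

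Let $g,g'$ generate the stabilizers of $\tilde\gamma,\tilde\gamma'$, chosen to translate in the same direction. Let $b_k$ be the closed curve represented by $g'g$. This choice is topological, so $b_k$ does not depend on the point of $\T$. The trace formula for a product of two translations gives
$$\cosh(\ell_{b_k}/2)=\cosh^2(\ell_\gamma/2)+\sinh^2(\ell_\gamma/2)\cosh p .$$
Since $\sinh(\ell_\gamma/2)=1/\sinh w$ and $\ell_\gamma\le B$, we get $\ell_{b_k}=2(p-2w)+O(1)$ and $\cosh(\ell_{b_k}/2)\ge3$. Put $\beta^\flat=\frac12\sum_kb_k$. The first assertion follows.

The class $b_k$ is also represented by the loop that runs from $z$ to $z'$, once around the boundary of the collar, back to $z$, and once around the boundary again. This loop has length $\ell_{b_k}+O(1)$, and $\ell_{b_k}$ is bounded below. So its lift stays within distance $O(1)$ of the axis of $g'g$. Projection to the axis is onto and does not increase length. By Lemma~\ref{Hessian}(1), therefore, $\int_{b_k}V$ is at most a constant times the integral of $V$ over the loop.

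That integral is $\lesssim\int_{\beta_k}V$, because $\beta_k$ fellow travels $[z,z']$ and continues for a distance at least $w$ beyond each end. Now sum over $k$ and use Lemma~\ref{Hessian}(2).
\end{proof}

\begin{proposition}[Lengthening]\label{Gain}
For each $\rho>0$ there are $B,\eta>0$ with the following property. Let $x\in C$, and let $\beta$ be a curve with $\ell_\beta(x)\ge\rho$. Then there is a curve $\gamma$ crossing $\beta$, with $\ell_\gamma(x)\le B$, such that one of the following holds:
\begin{itemize}
\item $\ell_\gamma\le B$ at some point of $E$;
\item there is $y\in C$ with $\ell_\gamma(y)\le B$ and $\ell_\beta(y)\ge(1+\eta)\ell_\beta(x)$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\ell_0=\ell_\beta(x)$. We first find constants $B_0,\delta>0$ and a curve $\gamma$ crossing $\beta$ such that
$$\ell_\gamma(x)\le B_0\qquad\text{and}\qquad c(x)\ge\delta\ell_0 .$$
Let $P$ be a Bers pants decomposition of $x$. Suppose $\beta\notin P$. The arcs of $\beta$ outside the collars of $P$ have bounded length, and they alternate with arcs of definite length inside the collars. So some $\gamma\in P$ will do. Suppose instead that $\beta\in P$. Then $\rho\le\ell_0\le L$, and a shortest curve dual to $\beta$ will do.

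Put $B=B_0+1$ and $U=\{\ell_\gamma\le B\}$. We may assume that $U$ misses $E$. On $U$ we have $c\gtrsim n=i(\beta,\gamma)$. So by Lemma~\ref{Flat} there are constants $C_1,C_2$ for which the smooth function $u=\ell_\beta-\ell_{\beta^\flat}+C_1n$ satisfies
\begin{equation}\label{eqU}
c\le u\le C_2c\le C_2\ell_\beta\qquad\text{on }U.
\end{equation}
Let $u_0=u(x)$, so that $u_0\ge\delta\ell_0$. Fix a smooth $\varphi\ge0$ which vanishes on $[0,B_0]$ and has $\varphi(B)=1$. For a constant $\epsilon>0$ to be chosen, define
$$\psi=\ell_\beta+\epsilon\max\bigl\{\tfrac12u_0,\ u-2C_2\ell_0\,\varphi(\ell_\gamma)\bigr\}.$$

We claim that $\psi$ is convex on $U$ for a uniform choice of $\epsilon$. It is the maximum of two smooth functions, and the first is convex. So it suffices to show that the second has nonnegative Hessian wherever it realizes the maximum. Its second derivative along a unit speed geodesic is
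\begin{equation}\label{eqSecond}
(1+\epsilon)\ell_\beta''-\epsilon\,\ell''_{\beta^\flat}-2\epsilon C_2\ell_0\,(\varphi\circ\ell_\gamma)'' .
\end{equation}
The first term is $\gtrsim\int_\beta V$ by Lemma~\ref{Hessian}. The second has size $O(\epsilon)\int_\beta V$ by Lemma~\ref{Flat}. The third vanishes unless $B_0\le\ell_\gamma\le B$. In that range \eqref{eqCutoff} gives $c\,|(\varphi\circ\ell_\gamma)''|\lesssim\int_\beta V$.

At the points under consideration $u\ge u_0/2$, so $c\gtrsim\ell_0$ by \eqref{eqU}. Hence the third term also has size $O(\epsilon)\int_\beta V$. So \eqref{eqSecond} is positive once $\epsilon$ is small in terms of $\rho$ and the genus. This proves the claim.

Lemma~\ref{Cap} now gives $y\in C$ with $\ell_\gamma(y)=B$ and $\psi(y)\ge\psi(x)=\ell_0+\epsilon u_0$. If $u(y)\le2C_2\ell_0$, then $\psi(y)=\ell_\beta(y)+\epsilon u_0/2$, and so $\ell_\beta(y)\ge(1+\epsilon\delta/2)\ell_0$. Otherwise \eqref{eqU} gives $\ell_\beta(y)\ge2\ell_0$. Take $\eta=\min\{1,\epsilon\delta/2\}$.
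\end{proof}

\subsection{Leaving a thin collar}

Proposition~\ref{Gain} says nothing about a very short curve. The next result lets such a curve grow to definite length while retaining the quantity $m_b$, up to an error.

\begin{proposition}[Opening a collar]\label{Open}
For each sufficiently small $\rho>0$ there is a constant $K$ with the following property. Let $b$ be a curve crossing $\gamma$, suppose that $\ell_\gamma>2\rho$ on $E$, and let $x\in C$ satisfy $\ell_\gamma(x)\le2\rho$. Then there is $z\in C$ with
$$\rho\le\ell_\gamma(z)\le2\rho\qquad\text{and}\qquad m_b(z)\ge m_b(x)-1-K\,d(x,z)^2 .$$
\end{proposition}

\begin{proof}
Take $\rho$ so small that a curve of length at most $2\rho$ belongs to every Bers pants decomposition. For $K$ to be chosen, let $\sigma$ be the supremum of $m_b+Kd(x,\cdot)^2$ on the compact set $C\cap\{\ell_\gamma\le2\rho\}$. It is finite by Lemma~\ref{Twist}(2). Choose a point $z$ of that set where the value exceeds $\sigma-1$. Since $\sigma\ge m_b(x)$, it only remains to show that $\ell_\gamma(z)\ge\rho$.

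Suppose not. Let $P\ni\gamma$ be a Bers pants decomposition of $z$, and let
$$U=\{\ell_\gamma\le2\rho\}\cap\bigcap_{\gamma'\in P-\{\gamma\}}\{\ell_{\gamma'}\le L+1\}.$$
This set is closed and convex, and it misses $E$. By Lemma~\ref{Twist}(1), some curve $b'$ dual to $\gamma$ in $P$ has $\tw_y(b')=\tw_y(b)+O(1)$ for all $y$. By Lemma~\ref{Twist}(3), the convex function $f=\ell_{b'}/i(b',\gamma)$ then satisfies $|f-m_b|\le C_3$ on $U$, with $C_3$ uniform.

Fix smooth functions $\varphi_0,\varphi_1\ge0$ vanishing on $[0,\rho]$ and $[0,L]$ respectively, with $\varphi_0(2\rho)=\varphi_1(L+1)=1$. Put
$$h=\varphi_0(\ell_\gamma)+\sum_{\gamma'\in P-\{\gamma\}}\varphi_1(\ell_{\gamma'}).$$
Then $h(z)=0$, and $h\ge1$ on $\partial U$. By \eqref{eqCutoff}, $|h''|$ is uniformly bounded on $U$. So we can choose $K$, depending only on $\rho$ and the genus, such that
$$\psi=f+Kd(x,\cdot)^2-(2C_3+2)h$$
is convex on $U$. Now $\psi(z)>\sigma-1-C_3$, whereas $\psi\le\sigma-2-C_3$ on $C\cap\partial U$. This contradicts Lemma~\ref{Cap}.
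\end{proof}

\section{Hulls of cobounded sets: Proof of Theorem~\ref{HullThm}}\label{SecHull}

Fix $\mathcal B$ and $D$. Fix $\rho$ small enough for Proposition~\ref{Open}, and such that every curve has length greater than $2\rho$ on every surface in $\mathcal B$. Let $B,\eta$ be the constants of Proposition~\ref{Gain} for this $\rho$.

For $A\subset\T$ define the \emph{height} of $y\in\T$ over $A$ to be
$$H_A(y)=\inf_{a\in A}i(L_a,L_y).$$
If $A$ is $\mathcal B$--cobounded, a bound on $H_A(y)$ gives a bound on $d_\T(y,A)$. Also $\Hull(A)$ is the closure of the union of the hulls of the finite subsets of $A$. So it suffices to bound $H_A$ uniformly on those hulls.

Suppose there is no bound. Then there are $\mathcal B$--cobounded, $D$--quasiconvex sets $A_n$, and finite subsets $E_n\subset A_n$ with hulls $C_n$, such that
$$M_n=\sup_{C_n}H_{A_n}\longrightarrow\infty .$$
We pass to subsequences freely. Each use of the argument below does so only finitely often.

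\subsection{Passing to a limit}

Choose $x_n\in C_n$ with $H_{A_n}(x_n)\ge M_n/2$, and $a_n\in A_n$ with $i(L_{a_n},L_{x_n})\le2M_n$. After translating by elements of $\MCG$, we may assume that $a_n$ converges to a point $x_0$, which we take as base point. By \eqref{eqWolpert} we have $\norm{x_n}\asymp M_n$. So we may assume that
$$L_{x_n}/M_n\longrightarrow\lambda,$$
a nonzero measured lamination. Let $\lambda_0$ be a minimal component of $\lambda$, chosen not to be a closed curve if possible. Consider the compact set of measured laminations
$$Z=\{\nu:\ \norm\nu=1,\ i(\nu,\lambda_0)=0\}.$$
Say that a sequence $y_n\in\T$ \emph{tends to $Z$} if $\norm{y_n}\to\infty$ and every accumulation point of $L_{y_n}/\norm{y_n}$ lies in $Z$.

The following lemma is a form of the contraction property of cobounded geodesics \cite{MinskyProj}.

\begin{lemma}\label{Zlemma}
No sequence $e_n\in A_n$ has a subsequence tending to $Z$. Moreover there is a constant $\Theta$ such that every sequence or subsequence $y_n\in C_n$ tending to $Z$ satisfies $\norm{y_n}\le\Theta M_n$ for large $n$.
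\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of all subsequential limits of sequences $L_{e_n}/\norm{e_n}$ with $e_n\in A_n$. It is compact. We show that $i(\xi,\nu)>0$ for all $\xi\in\mathcal A$ and $\nu\in Z$. This is clear if $\xi$ is a multiple of a Liouville current, so assume that $\xi$ arises from a sequence with $\norm{e_n}\to\infty$.

By stability of cobounded geodesics \cite[Theorem 3.4]{FM}, the Teichm\"uller segments $[x_0,e_n]$ lie in a uniform neighborhood of $[a_n,e_n]$, and hence of $A_n$. So they subconverge to a cobounded ray $r$. By \S\ref{SecCurrents} its direction is $\xi$.

Suppose that $i(\xi,\nu)=0$. Then $\nu$ is a multiple of $\xi$. Since $i(\nu,\lambda_0)=0$, so is $\lambda_0$, and therefore so is $\lambda$. It follows that $i(L_{r(t)},\lambda)\to0$ as $t\to\infty$.

On the other hand, for each fixed $t$ the point $r(t)$ is within a uniform distance of $A_n$ when $n$ is large. So \eqref{eqWolpert} gives $i(L_{r(t)},L_{x_n})\gtrsim H_{A_n}(x_n)\ge M_n/2$. Hence $i(L_{r(t)},\lambda)$ has a positive lower bound independent of $t$. This is a contradiction.

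Thus $i$ has a positive minimum on $\mathcal A\times Z$. Since $i(\nu,\nu)=0$ for $\nu\in Z$, the two sets are disjoint, which is the first assertion. Now let $y_n\in C_n$ tend to $Z$. For large $n$ and all $e\in A_n$, the number $i(L_e,L_{y_n})$ is at least half that minimum times $\norm e\norm{y_n}$. Since $\norm e$ is bounded below, we get $M_n\ge H_{A_n}(y_n)\ge\norm{y_n}/\Theta$, with $\Theta$ independent of the sequence.
\end{proof}

In each of the two cases below we find points of $C_n$ which tend to $Z$ and violate this bound.

\subsection{Case 1: $\lambda_0$ is not a closed curve}

Realize all laminations as geodesic laminations on $x_0$. Let $Y$ be the smallest subsurface with geodesic boundary containing $\lambda_0$, and let $\beta$ be a nonperipheral curve in $Y$. Then $i(\lambda_0,\beta)>0$.

The components of $Y-\lambda_0$ are ideal polygons and crowns. A complete geodesic which meets the interior of $Y$ and misses $\lambda_0$ must run out one of their spikes, and so it accumulates on $\lambda_0$. Therefore:
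\begin{equation}\label{eqContain}
\parbox{0.8\textwidth}{a geodesic lamination which meets $\beta$ and does not cross $\lambda_0$ contains the support of $\lambda_0$.}
\end{equation}

\begin{lemma}\label{Cross}
Suppose that $\norm{y_n}\to\infty$ and $L_{y_n}/\norm{y_n}\to\nu$. Let $\alpha_n$ be curves with $\ell_{\alpha_n}(y_n)\le B$, converging in the Hausdorff topology to a lamination $\alpha_\infty$. Then $\alpha_\infty$ does not cross the support of $\nu$.
\end{lemma}

\begin{proof}
Otherwise there are a short segment in a lifted leaf of $\alpha_\infty$, and a small open set $W$ of geodesics in $\hyp^2$ crossing its interior transversely, with $\nu(W)>0$. For large $n$, every geodesic of $W$ crosses a nearby short segment in a lift of $\alpha_n$. Hence
$$\ell_{\alpha_n}(y_n)=i(L_{y_n},\alpha_n)\ge L_{y_n}(W)\ge\tfrac12\nu(W)\norm{y_n},$$
which tends to infinity.
\end{proof}

We claim that for each $j\ge0$ there are, along a subsequence, points $y_n^j\in C_n$ such that $L_{y^j_n}/M_n$ converges to a measured lamination $\lambda^j$ with
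$$\operatorname{supp}\lambda^j\supset\operatorname{supp}\lambda_0,\qquad \norm{\lambda^j}\le\Theta,\qquad i(\lambda^j,\beta)\ge(1+\eta)^j\,i(\lambda,\beta).$$
Since $i(\lambda^j,\beta)\le C_\beta\norm{\lambda^j}$, this is impossible for large $j$.

For $j=0$ take $y^0_n=x_n$, which tends to $Z$. Suppose that $y_n^j$ has been found. Then $\ell_\beta(y^j_n)\to\infty$, so Proposition~\ref{Gain} gives curves $\alpha_n$ crossing $\beta$ with $\ell_{\alpha_n}(y_n^j)\le B$. Let $\alpha_\infty$ be their Hausdorff limit. It meets $\beta$, and by Lemma~\ref{Cross} it does not cross $\lambda_0$. So by \eqref{eqContain} it contains the support of $\lambda_0$.

It follows that \emph{every} sequence $y_n$ with $\ell_{\alpha_n}(y_n)\le B$ tends to $Z$. Indeed, $\ell_{\alpha_n}(x_0)\to\infty$, which forces $\norm{y_n}\to\infty$. And by Lemma~\ref{Cross}, no accumulation point of $L_{y_n}/\norm{y_n}$ crosses $\lambda_0$.

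By Lemma~\ref{Zlemma}, then, the first alternative of Proposition~\ref{Gain} fails for large $n$. The second gives points $y_n^{j+1}\in C_n$ which tend to $Z$ and satisfy $\ell_\beta(y_n^{j+1})\ge(1+\eta)\ell_\beta(y^j_n)$. By Lemma~\ref{Zlemma} again, $\norm{y_n^{j+1}}\le\Theta M_n$. So we may pass to a limit $\lambda^{j+1}$, and it satisfies both inequalities of the claim. Its support meets $\beta$ and does not cross $\lambda_0$, so \eqref{eqContain} completes the induction. This rules out Case 1.

\subsection{Case 2: $\lambda$ is a weighted multicurve}

Write $\gamma$ for the curve underlying $\lambda_0$. Extend the support of $\lambda$ to a pants decomposition $Q$, and fix a curve $b$ dual to $\gamma$ in $Q$. Write $t(y)=\tw_y(b)$ for the twisting about $\gamma$.

We have $\ell_Q(x_n)=o(M_n)$, while $\ell_b(x_n)/M_n\to i(\lambda,b)>0$. So by Lemma~\ref{Twist}(3) there is $\delta>0$ with $m_b(x_n)\ge2\delta M_n$ for large $n$.

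\medskip\noindent\textbf{Step 1: making $\gamma$ long enough.}
We find $z_n\in C_n$ such that
\begin{equation}\label{eqStart}
\ell_\gamma(z_n)\ge\rho,\qquad |t(z_n)|\,\ell_\gamma(z_n)\ge\delta M_n,\qquad \tau_n:=|t(z_n)|\to\infty .
\end{equation}
If $\ell_\gamma(x_n)\ge\rho$ along a subsequence, take $z_n=x_n$. The last condition holds because $\ell_\gamma(x_n)=o(M_n)$.

Otherwise let $z_n$ be the point given by Proposition~\ref{Open}. Since $\ell_\gamma(z_n)$ is bounded, any subsequence with $\norm{z_n}\to\infty$ tends to $Z$. So $\norm{z_n}\lesssim M_n$ by Lemma~\ref{Zlemma}, and then $d(x_n,z_n)\lesssim\log M_n$ by Lemma~\ref{LogDist}. Thus
$$m_b(z_n)\ge2\delta M_n-O(\log^2M_n).$$
As $\rho\le\ell_\gamma(z_n)\le2\rho$, this gives \eqref{eqStart}.

\medskip\noindent\textbf{Step 2: lengthening $\gamma$ without losing the twisting.}
We make two observations.

First, suppose that $\ell_\gamma\ge\rho$ at two points $y,y'$, and that some curve $\alpha$ crossing $\gamma$ has length at most $B$ at both. By Lemma~\ref{Twist}(2), $\tw(\alpha)$ is bounded at both points. So by Lemma~\ref{Twist}(1),
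\begin{equation}\label{eqPersist}
|t(y)-t(y')|\le C_4
\end{equation}
for a uniform constant $C_4$.

Second, a sequence $y_n$ with $\ell_\gamma(y_n)\ge\rho$ and $|t(y_n)|\to\infty$ tends to $Z$. This is because Lemma~\ref{Twist}(2) gives
\begin{equation}\label{eqLower}
C_b\norm{y_n}\ge\ell_b(y_n)\ge\bigl(\tfrac12|t(y_n)|-1\bigr)\ell_\gamma(y_n),
\end{equation}
so that $\norm{y_n}\to\infty$ and $\ell_\gamma(y_n)/\norm{y_n}\to0$.

We claim that for each $j\ge0$ and all large $n$ there is $y_n^j\in C_n$ with
$$\ell_\gamma(y_n^j)\ge(1+\eta)^j\ell_\gamma(z_n)\qquad\text{and}\qquad |t(y^j_n)|\ge\tau_n-jC_4 .$$
Start with $y^0_n=z_n$. Given $y_n^j$, apply Proposition~\ref{Gain} to the curve $\gamma$, which plays the role of $\beta$ there. Suppose that the first alternative held for infinitely many $n$. By \eqref{eqPersist} we would get points $e_n\in E_n$ with $|t(e_n)|\to\infty$. These would tend to $Z$, contrary to Lemma~\ref{Zlemma}. So the second alternative holds for large $n$. Together with \eqref{eqPersist}, it gives $y_n^{j+1}$.

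For each fixed $j$ the sequence $y_n^j$ tends to $Z$. Combining Lemma~\ref{Zlemma} with \eqref{eqLower} and \eqref{eqStart}, we obtain for large $n$
$$C_b\Theta M_n\ \ge\ \tfrac13\tau_n(1+\eta)^j\ell_\gamma(z_n)\ \ge\ \tfrac13\delta(1+\eta)^jM_n .$$
This is impossible for large $j$. So Case 2 is ruled out as well, and Theorem~\ref{HullThm} is proved.\qed

\section{Convex cocompact subgroups}

\begin{proof}[Proof of Theorem~\ref{Main}]
$(1)\Rightarrow(3)$. The set $G\cdot K$ is cobounded, and it has finite Hausdorff distance from a quasiconvex orbit. So it is quasiconvex, by stability of cobounded geodesics \cite[Theorem 3.4]{FM}. By Theorem~\ref{HullThm}, its hull is a closed invariant set within bounded Teichm\"uller distance of an orbit. Since the Teichm\"uller metric is proper, the action on the hull is cocompact.

\smallskip
$(3)\Rightarrow(4)$. Using (3) repeatedly, choose closed, convex, invariant, cocompact sets $C_1\subset C_2\subset\cdots$ which exhaust $\T$, each contained in the interior of the next. By cocompactness, the distance $\epsilon_k$ from $C_k$ to $\T-C_{k+1}$ is positive. The function
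$$f=\sum_{k\ge1}\frac{d(\cdot,C_k)}{\epsilon_k}$$
is a locally finite sum of continuous, convex, invariant functions. It is at least $k$ outside $C_{k+1}$, so it is proper on $\T/G$.

\smallskip
$(4)\Rightarrow(2)$. Take a nonempty sublevel set.

\smallskip
$(2)\Rightarrow(1)$. Let $C$ be the convex set. It is a proper $\mathrm{CAT}(0)$ space on which $G$ acts properly and cocompactly. So $G$ is finitely generated, and its orbit map to $(\T,d)$ is a quasi-isometric embedding. The orbit map of $\MCG$ is Lipschitz, so $G$ is undistorted in $\MCG$.

An element $g\in G$ of infinite order has an axis in $C$ \cite[Chapter II.6]{BH}. If a power of $g$ fixed a curve $\alpha$, then $\ell_\alpha$ would be periodic along the axis, contradicting its strict convexity. So $g$ is pseudo-Anosov.

Bestvina, Bromberg, Kent and Leininger \cite{BBKL} proved that a finitely generated, undistorted subgroup whose infinite order elements are all pseudo-Anosov is convex cocompact. Apply this to the orientation preserving subgroup of $G$, which has index at most $2$.
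\end{proof}

\begin{proof}[Proof of Corollary~\ref{CoreCor}]
The group $G$ is infinite and word hyperbolic, so it has elements of infinite order. They are pseudo-Anosov. Each has at most one axis in $\T$, because the curvature is negative.

Let $X$ be any nonempty closed convex invariant set, and let $x\in X$. Then $X$ contains $\Hull(G\cdot x)$, on which $G$ acts cocompactly by Theorem~\ref{Main}. Every infinite order element therefore has its axis in $\Hull(G\cdot x)$. So the hull of the union of these axes is contained in every such $X$, and $G$ acts cocompactly on it. This is $\Core(G)$.

By cocompactness, the sectional curvatures on an invariant neighborhood of $\Core(G)$ lie between two negative constants. After rescaling, $\Core(G)$ is thus complete, contractible and locally $\mathrm{CAT}(-1)$. By the Cartan--Hadamard theorem \cite[Chapter II.4]{BH} it is $\mathrm{CAT}(-1)$.
\end{proof}

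\end{document}
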